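\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_t}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{A conservation law for anisotropic curvature energies in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Weak critical points of the Willmore energy and of its rotation invariant analogues in dimension $2m$ are known to be smooth. We show that no symmetry is needed. Every weak immersion that is critical for an elliptic polynomial curvature energy of critical growth parametrizes a smooth submanifold. Examples are the anisotropic Willmore and Helfrich energies. We also prove smoothness for nonparametric higher order variational problems in the critical dimension. Averaging the inverse of the principal symbol reveals an antisymmetric potential, which leads to a conservation law.
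\end{abstract}

\section{Introduction}

An elliptic system whose nonlinearity is merely integrable may have bounded discontinuous solutions \cite{Fr}. Geometric problems often behave better, and one would like to know which of their features is responsible. For systems $-\Delta u=\Omega\cdot\nabla u$ on a disc, Rivi\`ere \cite{Ri1} showed that antisymmetry of $\Omega$ suffices. Lamm and Rivi\`ere \cite{LR} treated fourth order, and de Longueville and Gastel \cite{dLG} treated order $2m$ in dimension $2m$. In \cite{dLG}, the roughest coefficient is the sum of an antisymmetric term and a term in a Sobolev--Lorentz space with second exponent $1$. A rotation removes the first term, and a fixed point argument in $W^{m,2}\cap L^\infty$ removes the second. The outcome is an invertible matrix function $A$ that turns the system into a conservation law.

Curvature energies of immersions pose a similar problem. Simon \cite{Si} proved regularity for minimizers of the Willmore energy $\int H^2$, and Rivi\`ere \cite{Ri2} proved it for all weak critical points. There are versions for Riemannian ambient spaces \cite{MR} and for the Helfrich energy \cite{MSc}. Bernard, Lan, Martino and Rivi\`ere \cite{BLMR} recently settled the case of four-dimensional energies with leading term $\int|dH|^2$, and Lan \cite{La} extended their theorem to all even dimensions. In all these results the critical part of the integrand is invariant under rotations. This invariance supplies one of the conservation laws on which the method of \cite{Ri2} rests, see \cite{Be}.

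Many natural energies lack it. If $\gamma$ is a smooth elliptic surface tension, extended $1$-homogeneously, and $\nu$ is the unit normal of a surface $\Phi$ in $\R^3$, then $H_\gamma=\mathrm{div}_\Phi\,D\gamma(\nu)$ is the anisotropic mean curvature. The anisotropic Willmore energy \cite{Cl} and the Helfrich energy with direction dependent moduli are
\begin{equation}\label{ex}
\int H_\gamma^2\,d\mathrm{vol},\qquad
\int\big(c_1(H-c_2)^2+c_3K+c_4\big)\,d\mathrm{vol},\quad c_i=c_i(\Phi,\nu),\ c_1>0.
\end{equation}
To our knowledge, it has been open whether their weak critical points are smooth.

We answer this question in every even dimension $n=2m$ and every codimension. Let $\pi$ be the Gauss map and $\nabla$ the tangential gradient. We consider
\begin{equation}\label{energy}
E(\Phi)=\int\cF(\Phi,\pi,\nabla\pi,\ldots,\nabla^m\pi)\,d\mathrm{vol},
\end{equation}
where $\cF$ is a polynomial of weight at most $n$ in the derivatives of $\pi$, and $\nabla^j\pi$ has weight $j$. The coefficients are arbitrary smooth functions of $\Phi$ and $\pi$. If the leading term satisfies the Legendre--Hadamard condition, \emph{every weak critical point is smooth after reparametrization} (Theorem \ref{main}). The integrand need not be close to an isotropic one. The same proof applies to nonparametric problems of higher order (Theorem \ref{nonpar}). This extends the regularity theorem for polyharmonic maps of Gastel and Scheven \cite{GS} to arbitrary elliptic Lagrangians of the same polynomial type.

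No antisymmetric potential is visible in these problems. The following observation tells us where to look for one. For a frozen principal part, a point source $F$ produces a singularity proportional to $GF\log|x|$, where $G$ is the spherical mean of the inverse symbol. We use $G$ to measure the length of sources. After averaging, the variational structure makes the nonlinearity orthogonal to the unknown in this metric. This leads to a formally linear system
\[
(-\Delta)^{m/2}v=(\Omega+Z)v+\text{error terms},\qquad\Omega^T=-\Omega .
\]
The term $Z$ records the deviation from the spherical mean. We have no $L^{2,1}$ bound for it, so the Lorentz hypothesis of \cite{dLG} is unavailable. However, their fixed point argument can be run with a single $L^\infty$ estimate in its place, and Lemma \ref{wente} provides that estimate for $Z$. We then construct $A$ as they do (Theorem \ref{cons}).

Two further ingredients come from earlier work. Nonlocal systems with antisymmetric potentials and their three-term commutators are due to Da Lio and Rivi\`ere \cite{DR}, and the gauge in Lemma \ref{gauge} is Schikorra's \cite{Sc}. That a vanishing spherical mean improves quadratic estimates for $L^1$ data is an idea of Maz'ya and Shaposhnikova \cite{MSh,Ma}, developed further by Stolyarov \cite{St}. Lemma \ref{wente} is a version with rough coefficients.

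\section{Preliminaries}

Throughout, $n=2m$. We work on the torus $\T=\R^n/(10\mathbb Z)^n$, which contains the balls $B_\rho$ for $\rho\le4$. We fix $q>2$ by
\[
n/q=m-\tfrac14,\qquad\text{so that}\quad n/q'=m+\tfrac14 .
\]
Fourier multipliers are set equal to zero at frequency zero. Let
\[
\Lambda=(-\Delta)^{m/2},\qquad J=(-\Delta)^{-m/2},\qquad R=D^mJ,
\]
so that $D^m=R\Lambda$ and $\Lambda=R^*D^m$. The letter $T$ denotes a multiplier with symbol $\tau(\zeta/|\zeta|)$, where $\tau\in C^\infty(S^{n-1})$. All constants in estimates for $T$ are bounded by a multiple of a fixed $C^k$ norm of $\tau$.

\subsection{Lorentz spaces and singular integrals}

We write $\|\cdot\|_{p,s}$ for the norm of $L^{p,s}(\T)$ and $I_\gamma$ for convolution with $|x|^{\gamma-n}$.

\medskip\noindent{\bf (1) Products and embeddings.}
We use the following standard facts \cite{ON,SW}, in which all first exponents lie in $(1,\infty)$. Multiplication maps $L^{p_1,s_1}\times L^{p_2,s_2}$ to $L^{p,s}$ if $\frac1p=\frac1{p_1}+\frac1{p_2}$ and $\frac1s\le\frac1{s_1}+\frac1{s_2}$. The spaces $L^{p,1}$ and $L^{p',\infty}$ are associate to each other. The operator $T$ is bounded on $L^{p,s}$, and $I_\gamma$ maps $L^{p,s}$ to $L^{p^*,s}$ if $n/p^*=n/p-\gamma$. In particular,
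\[
\|D^jb\|_{n/j,s}\le C\|\Lambda b\|_{2,s}\quad(1\le j\le m),\qquad\|JF\|_\infty\le C\|F\|_{2,1}.
\]
The space $\cA=W^{m,2}\cap L^\infty(\T)$, with norm $\|b\|_\infty+\|\Lambda b\|_2$, is an algebra. If $Y\in W^{m,q'}$, then $D^jY\in L^{n/(j+1/4)}$ for $0\le j\le m$. Hence $W^{m,q'}$ is a module over $\cA$, and it embeds into $L^{4n}\cap W^{m-1,2}$.

\medskip\noindent{\bf (2) Kernels and cutoff functions.}
Away from the origin, the kernels of $T$ and $D^jJ$, $j\le m$, are bounded by $C|x|^{-n}$ and $C|x|^{m-j-n}$. By Poisson summation, the kernel of $TJ$ is $|x|^{-m}\omega(x/|x|)$ plus a bounded function. The first term is the inverse Fourier transform of the symbol on $\R^n$. Thus $\omega$ is smooth, is constant if $\tau=1$, and has mean zero if $\tau$ has.

Let $\eta$ be smooth. Then $[\eta,T]$ is dominated by $I_{1/4}$ and maps $L^2$ to $L^q$. Likewise, $[\eta,D^jJ]$ is dominated by $I_{m-j+1/4}$. Finally, $[\eta,\Lambda D^l]$ maps $W^{m+l-1,2}$ to $L^2$.

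\medskip\noindent{\bf (3) Commutators.}
Put $\Gamma(a,b)=\Lambda(ab)-(\Lambda a)b-a\Lambda b$. Estimates of the following kind appear in \cite{DR,Sc}.

\begin{lemma}\label{comm}
Let $a,b\in\cA$, $\frac1s=\frac1{s_1}+\frac1{s_2}\le1$ and $p\in\{q,q'\}$. Then
\begin{align*}
\|[T,b]F\|_{2,s}&\le C\|\Lambda b\|_{2,s_1}\|F\|_{2,s_2},&
\|[T,b]F\|_p&\le C\|\Lambda b\|_2\|F\|_p,\\
\|\Gamma(a,b)\|_{2,s}&\le C\|\Lambda a\|_{2,s_1}\|\Lambda b\|_{2,s_2},&
\|\Gamma(a,b)\|_{q'}&\le C\|\Lambda a\|_2\|b\|_{W^{m,q'}}.
\end{align*}
\end{lemma}

\begin{proof}
Let $g=I_{1/2}|Db|$, so $\|g\|_{2n,s_1}\le C\|\Lambda b\|_{2,s_1}$. The potential estimate for Sobolev functions on a ball of radius $2|x-y|$ gives $|b(x)-b(y)|\le C|x-y|^{1/2}(g(x)+g(y))$. Therefore
\[
|[T,b]F|\le C\big(g\,I_{1/2}|F|+I_{1/2}(g|F|)\big),
\]
and the first line follows from fact (1). Leibniz' rule gives
\[
\Gamma(a,b)=[R^*,a]D^mb+[R^*,b]D^ma+R^*\sum_{0<j<m}D^ja*D^{m-j}b,
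\]
where $*$ denotes a fixed bilinear map. This implies the second line. For its last estimate, the two terms of $[R^*,b]D^ma$ are bounded separately by $C\|b\|_{4n}\|\Lambda a\|_2$.
\end{proof}

\noindent{\bf (4) A substitute for $L^{2,1}$.}
Let $\cZ$ be the space of functions for which
\[
\|Z\|_\cZ=\|Z\|_2+\sup\{\|J(bZ)\|_\infty:\|b\|_\cA\le1\}
\]
is finite. It contains $L^{2,1}$, it is a module over $\cA$, and $J$ maps it boundedly to $\cA$. The next lemma exhibits further elements of $\cZ$.

\begin{lemma}\label{wente}
Assume that $\tau$ has mean zero on $S^{n-1}$. If $f\in L^1$, $Jf\in L^2$ and $b\in\cA$, then
\[
\|J(b\,TJf)\|_\infty\le C\|b\|_\infty\|f\|_1+C\|\Lambda b\|_2\|Jf\|_2 .
\]
In particular, $\|TJf\|_\cZ\le C(\|f\|_1+\|Jf\|_2)$.
\end{lemma}

\begin{proof}
The convolution defining $J(b\,TJf)$ converges absolutely at almost every point. We translate such a point to $0$. The kernel of $J$ is $c|x|^{-m}1_{B_1}$ plus a bounded function, and the latter contributes at most $C\|b\|_\infty\|f\|_1$. It remains to estimate
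\[
\int_{\delta<|x|<1}|x|^{-m}\,b(x)\,TJf(x)\,dx
\]
uniformly in $\delta$. Let $b^\circ(x)$ be the mean of $b$ over the sphere of radius $|x|$. Poincar\'e's inequality on spheres yields
\[
\int_{B_1}|b-b^\circ|^2|x|^{-n}\,dx\le C\int_{B_1}|Db|^2|x|^{2-n}\,dx\le C\|Db\|_{n,2}^2 .
\]
So $b-b^\circ$ contributes at most $C\|\Lambda b\|_2\|Jf\|_2$.

Put $K_0(x)=|x|^{-m}\omega(x/|x|)$. By Fubini's theorem and fact (2), the contribution of $b^\circ$ is at most $C\|b\|_\infty\|f\|_1$ once we show
\[
\Big|\int_{\delta<|x|<1}|x|^{-m}b^\circ(x)K_0(x-y)\,dx\Big|\le C\|b\|_\infty\qquad(0<|y|<2).
\]
The integral of $|x|^{-m}|x-y|^{-m}$ over $|x|\le2|y|$ is finite, and it is independent of $y$ because $n=2m$. For $|x|>2|y|$ we have $|K_0(x-y)-K_0(x)|\le C|y||x|^{-m-1}$, and this error also gives a bounded integral. Finally, $K_0$ integrates to zero against any radial function on an annulus.
\end{proof}

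\noindent{\bf (5) Norms that detect $L^q$.}
For $0<t\le1$, $s\in\{2,\infty\}$, $F\in L^2$ and $Y\in\cA$, define
\[
|F|_{s,t}=\inf_{F=F_1+F_2}\big(\|F_1\|_{2,s}+t\|F_2\|_q\big),\qquad
\tn Y=\|Y\|_\cA+t^{-1}\|Y\|_{W^{m,q'}} .
\]
If $|F|_{\infty,t}\le Ct$ for all $t$, then $F\in L^q$ by Fatou's lemma. We have $\tn{bY}\le C\|b\|_\cA\tn Y$. Estimating $F_1$ and $F_2$ separately, by Lemma \ref{comm} and $\|YV\|_{q'}\le\|Y\|_{4n}\|V\|_2$, we find
\begin{align}
|\langle F,[T,Y]V\rangle|+|\langle F,\Gamma(b,Y)\rangle|&\le C|F|_{\infty,t}\big(\|V\|_2+\|\Lambda b\|_2\big)\tn Y,\label{pair1}\\
|\langle F,YV\rangle|&\le C\min\big\{|F|_{\infty,t}\|V\|_{2,1},\ |F|_{2,t}\|V\|_2\big\}\tn Y.\label{pair2}
\end{align}
No constant in this paper depends on $t$.

\subsection{A rotation gauge}

We include the short proof of the following version of Schikorra's gauge \cite{Sc}.

\begin{lemma}\label{gauge}
Let $\Omega\in L^2(\T,so(M))$ with $\|\Omega\|_2\le\theta\le1$. There is $P\in W^{m,2}(\T,O(M))$ with
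\[
\|\Lambda P\|_2+\|\Lambda P-P\Omega\|_{2,1}\le C\theta .
\]
\end{lemma}

\begin{proof}
By the direct method, the $L^2$ norm of $Z_0=\Lambda P-P\Omega$ has a minimizer $P$ in $W^{m,2}(\T,O(M))$. Comparison with $\Id$ gives $\|Z_0\|_2\le\theta$ and $\|\Lambda P\|_2\le2\theta$. We vary $P$ by $e^{s\xi}P$, with $\xi$ smooth and antisymmetric. Since $Z_0\cdot\xi Z_0=0$, we obtain
\[
|\langle Z_0P^T,\Lambda\xi\rangle|=|\langle Z_0,\Gamma(\xi,P)\rangle|\le C\theta^2\|\Lambda\xi\|_{2,\infty}.
\]
The mean of $Z_0P^T$ is at most $C\theta$. Hence its antisymmetric part has $L^{2,1}$ norm at most $C\theta$. Its symmetric part is $-\frac12\Gamma(P,P^T)$, because $PP^T=\Id$. Lemma \ref{comm} bounds this in $L^{2,1}$.
\end{proof}

\section{Curvature energies and their equations}

\subsection{The variational problems}\label{problems}

Let $U\subset\R^n$ be bounded and open, let $l\ge0$, and let $\W$ be the space of symmetric $l$-linear maps from $\R^n$ to $\R^d$. For $u\in W^{m+l,2}\cap W^{l,\infty}(U,\R^d)$ we write
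\[
w=D^lu,\qquad y=(x,u,\ldots,D^{l-1}u),\qquad z=(y,w).
\]
We give $D^jw$ the weight $j$. A \emph{Lagrangian of critical growth} is a polynomial $L(z,Dw,\ldots,D^mw)$ of weight at most $n$ in the derivatives of $w$. Its coefficients are smooth functions of $z$ near a compact set $\mathcal K$ that contains the values of $z$. We call $u$ \emph{critical} if the first variation of $\int L\,dx$ vanishes in all directions $X\in C_c^\infty(U,\R^d)$.

Write the part of $L$ that is quadratic in $D^mw$ as $\frac12Q(z)[D^mw,D^mw]$. Symmetric endomorphisms $\hat Q(z,\zeta)$ of $\W$ and $a(z,\zeta)$ of $\R^d$ are defined by
\[
Y\cdot\hat QY=Q[Y\otimes\zeta^m,Y\otimes\zeta^m],\qquad
\xi\cdot a\xi=(\xi\otimes\zeta^l)\cdot\hat Q(\xi\otimes\zeta^l),
\]
where powers of $\zeta$ are tensor powers. We treat two cases at once.

\medskip\noindent{\bf Case A: immersions.}
Here $l=1$, $d>n$, and $u=\Phi$ is a \emph{weak immersion}, which means that also $w^Tw\ge\lambda\,\Id$ for some $\lambda>0$. Put
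\[
w^+=(w^Tw)^{-1}w^T,\qquad\Pi=ww^+,\qquad\pi=\frac{w_1\wedge\ldots\wedge w_n}{|w_1\wedge\ldots\wedge w_n|}.
\]
Thus $\Pi$ is the tangent projection, and it is a smooth function of $\pi$. The Lagrangian is that of \eqref{energy}, with $\nabla b=(Db)w^+$ and $d\mathrm{vol}=\sqrt{\det w^Tw}\,dx$.

\medskip\noindent{\bf Case B: nonparametric problems of higher order.}
Here $m+l\ge2$ and $L$ is any Lagrangian of critical growth. We put $\Pi=0$ and $\pi=w$. Terms containing $w^+$ are to be omitted.

\medskip
In both cases let $\Pi^\perp=\Id-\Pi$. We call the problem \emph{elliptic} if
\begin{equation}\label{ell}
\xi\cdot a(z,\zeta)\xi>0\qquad\text{for }z\in\mathcal K,\quad\zeta\ne0,\quad\xi=\Pi^\perp\xi\ne0 .
\end{equation}
The derivative $\pi'$ of $\pi$ with respect to $w$ satisfies $\pi'=\pi'\Pi^\perp$. Since $D^mw$ enters $L$ only through $D^m\pi$, it follows that
\begin{equation}\label{normal}
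Q[V,V]=Q[\Pi^\perp V,\Pi^\perp V],\qquad a\Pi=0 .
\end{equation}

For the energies \eqref{ex}, ellipticity is tested on second fundamental forms $\zeta\otimes\zeta$. Their quadratic parts then equal $(D^2\gamma(\nu)[\zeta,\zeta])^2$ and $c_1H^2$, so both are elliptic, whatever $c_3$ is. Energies with leading term $|\nabla^{m-1}H|^2$ are elliptic too. Curvature energies in a Riemannian manifold take the form \eqref{energy} in a chart, so they are included.

\subsection{The Euler--Lagrange equation on a small ball}\label{local}

Let $u$ be a critical point of an elliptic problem. Fix $x_0\in U$ and a small $r>0$. Replace $z$ by $z(x_0+r\,\cdot)$ and $u$ by $r^{-l}u(x_0+r\,\cdot)$, so that still $w=D^lu$.

We extend $z$ from $B_3$ to $\T$. Choose $\eta_*\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Let $u_0$ be the polynomial of degree at most $l$ such that $D^j(u-u_0)$ has mean zero on $B_4$ for $0\le j\le l$. Replace $w$ by $D^lu_0+D^l(\eta_*(u-u_0))$ and $y$ by $y(0)+\eta_*(y-y(0))$. These functions are bounded uniformly in $r$. The norms $\|D^jw\|_{n/j}$ are scale invariant, and $\|y-y(0)\|_{W^{m+1,2}}\le Cr$. With Poincar\'e's inequality, this shows
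\[
\eps:=r+\|\Lambda w\|_2+\|\Lambda y\|_q\longrightarrow0\qquad\text{as }r\to0 .
\]
We assume $\eps\le1$. From now on, constants are independent of $r$. Smooth functions of $z$ are extended from a neighbourhood of $\mathcal K$ by a cutoff, so identities between them remain valid for $x\in B_3$.

A \emph{$\pi$-product} is a product of a smooth function of $z$ and of factors $D^jw$ or $D^j\pi$ with $1\le j\le m$, at least one of which is a derivative of $\pi$. The function of $z$ is not counted as a factor. There is a smooth $\kappa(w)=\Pi^\perp\kappa(w)$ with
\[
\Pi^\perp Dw=\kappa D\pi,\qquad D\pi=\pi'\kappa D\pi .
\]
In Case A this follows by differentiating $\Pi^\perp w=0$. Differentiating $m-1$ more times, we get
\begin{equation}\label{top}
\Pi^\perp D^mw=\kappa D^m\pi+\ldots,\qquad D^m\pi=\pi'\Pi^\perp D^mw+\ldots,
\end{equation}
where the dots are $\pi$-products of weight $m$ with at least two factors.

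Let $\partial$ denote differentiation with respect to $w$, and $\partial_Y$ the derivative in the direction $Y\in\W$. We claim that for $X\in C_c^\infty(B_3,\R^d)$,
\begin{multline}\label{EL}
\int QD^mw\cdot D^{m+l}X+\sum_{j=1}^m\int M_j\cdot D^{j+l}X\\
+\int\big(\tfrac12\partial Q[D^mw,D^mw]+M_0\big)\cdot D^lX=O\big(\eps\|X\|_{W^{m+l,q'}}\big).
\end{multline}
Here $M_j$ is a sum of $\pi$-products of weight $n-j$. They have at least two factors, and at least three if $j=0$. We extend $M_j$ by zero outside $B_3$.

To see this, note that each term of weight $n$ in $L$ contains at least two derivatives of $\pi$. Its derivative with respect to $D^jw$ is therefore a sum of $\pi$-products of weight $n-j$. A single factor can occur only for $j=m$. For $j=0$, two factors can occur only if both have order $m$. In these exceptional terms we replace $D^m\pi$ by $\pi'D^mw$, using \eqref{top}. They then form the linear part $QD^mw$ and the quadratic part $\frac12\partial Q[D^mw,D^mw]$, respectively.

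All other terms of the first variation carry a factor $r$. Those from monomials of lower weight pair a function in $L^{n/(n-j-1)}$ with $D^{j+l}X\in L^{n/(j+1/4)}$. Those from varying $y$ pair an $L^1$ function with $D^iX$ for some $i<l$, and $W^{m+1,q'}\subset L^\infty$. This proves \eqref{EL}.

\subsection{Inverting the principal part}

Choose $\eta_0\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and set
\[
f=-\eta_0\big(\tfrac12\partial Q[D^mw,D^mw]+M_0\big),\qquad\ph=Jf,\qquad h=\Lambda w .
\]
For $F\in\W$ and $|\zeta|=1$, write $F(\zeta)=F(\zeta,\ldots,\zeta)$ and define
\[
p(\zeta)F=F(\zeta)\otimes\zeta^l,\qquad k(z,\zeta)F=\big(a^+F(\zeta)\big)\otimes\zeta^l,\qquad a^+=(a+\Pi)^{-1}-\Pi .
\]
By \eqref{ell} and \eqref{normal}, $a^+$ is smooth and inverts $a$ on the normal space. Thus $k\hat Qp=\Pi^\perp p$. Our extension of $w$ satisfies $h=p(D)h$. A bar will denote the mean over $\zeta\in S^{n-1}$.

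We first show that
\begin{equation}\label{L2}
\|f\|_1+\|\ph\|_2\le C\eps .
\end{equation}
This is an inequality of Bourgain--Brezis type \cite{BB,Ma}. The bound for $f$ is H\"older's inequality. Testing \eqref{EL} with $\eta_0X$ and using $W^{m+1,2}\subset L^\infty$, we get $|\int f\cdot D^lX|\le C\eps\|X\|_{W^{m+l,2}}$ for all smooth $X$ on $\T$. By duality, $\|p(D)\ph\|_2\le C\eps$. For mollifications $f_\delta$ and $\ph_\delta$, Lemma \ref{wente} with $b=1$ gives
\[
\langle\bar p\ph_\delta,\ph_\delta\rangle=\|p(D)\ph_\delta\|_2^2-\langle J(p(D)-\bar p)Jf_\delta,f_\delta\rangle\le C\eps^2 .
\]
Since $\bar p$ is positive definite on $\W$, \eqref{L2} follows.

For $\eta\in C_c^\infty(B_2)$ put
\[
N_\eta(t)=|\eta\ph|_{\infty,t}+|\eta\Lambda\pi|_{\infty,t}.
\]
Our aim is to prove $N_\eta(t)\le Ct$. Consider a function $F$ with $\|F\|_2\le C\eps$. We call it \emph{controlled} if
\[
|\eta F|_{\infty,t}\le C(N_\eta(t)+t),
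\]
and \emph{negligible}, written $F\approx0$, if
\[
\|\eta F\|_{2,1}\le C\eps,\qquad|\eta F|_{2,t}\le C(\eps N_\eta(t)+t).
\]
These bounds are required for all $t$ and all $\eta\in C_c^\infty(B_2)$, with constants that may depend on $\eta$. Negligible functions are controlled. Functions with $L^q$ norm at most $C\eps$ are negligible. This covers all contributions of the zero frequency below.

Given a smooth symbol $\sigma(z,\zeta)$, expand it in spherical harmonics as $\sum\sigma_\nu(z)\tau_\nu(\zeta)$, and put $\Op(\sigma)=\sum\sigma_\nu(z(x))T_\nu$. The $\sigma_\nu$ decay faster than any power of $\nu$ in every $C^j$ norm on bounded sets. So the estimates of Section 2 can be summed, and $\Op(\sigma)$ is bounded on $L^{2,s}$ and $L^q$. We have four rules.

\medskip\noindent{\bf (R1)} \emph{$\Op(\sigma)$ preserves controlled functions and negligible functions.} Indeed, $\|[\eta,\Op(\sigma)]F\|_q\le C\eps$.

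\medskip\noindent{\bf (R2)} \emph{If $\|F\|_2\le C\eps$, then}
\[
\Op(\sigma)\Op(\tilde\sigma)F-\Op(\sigma\tilde\sigma)F\qquad\text{\emph{and}}\qquad\Op(\sigma)^*F-\Op(\sigma^*)F
\]
\emph{have $L^{2,1}$ norm at most $C\eps$. They are negligible if $F$ is controlled.} Both are sums of commutators $[T,b]$ with $\|\Lambda b\|_2\le C\eps$, composed with operators as in (R1). Moving $\eta$ onto $F$ costs $C\eps$ in $L^q$. By Lemma \ref{comm}, $[T,b]$ has norm at most $C\eps$ from $L^2$ to $L^{2,1}$, from $L^{2,\infty}$ to $L^2$, and from $L^q$ to $L^q$.

\medskip\noindent{\bf (R3)} \emph{Let $V$ be a $\pi$-product of weight $n-j$. If $1\le j\le m$ and $V$ has at least two factors, then $(D^jJ)^*V\approx0$, and also $V\approx0$ when $j=m$. If $j=0$ and $V$ has at least three factors, then}
\[
\Big|\int\eta V\cdot Y\Big|\le C(\eps N_\eta(t)+t)\tn Y .
\]
For the proof, we use
\begin{equation}\label{Dpi}
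\eta D^i\pi=D^iJ(\eta\Lambda\pi)+[\eta,D^iJ]\Lambda\pi
\end{equation}
to write $\eta D^i\pi=F_1+F_2$ with $\|F_1\|_{n/i,\infty}+t\|F_2\|_{n/(i-1/4)}\le C(N_\eta(t)+t)$. Any other factor, of order $i'$ say, has $L^{n/i',2}$ norm at most $C\eps$. Hence $\eta V=V_1+V_2$ with
\[
\|V_1\|_{n/(n-j),2}+t\|V_2\|_{n/(n-j-1/4)}\le C\eps(N_\eta(t)+t).
\]
For $j=0$ the first norm is replaced by $\|V_1\|_1$, since there are two other factors. For $j\ge1$ we also have $\|V\|_{n/(n-j),1}\le C\eps$. Facts (1) and (2) now give the claims.

\medskip\noindent{\bf (R4)} \emph{We have $\|\Op(\sigma)\ph-\bar\sigma\ph\|_\cZ\le C\eps$.} This follows from Lemma \ref{wente} and \eqref{L2}.

\begin{lemma}\label{rep}
We have
\[
\Pi^\perp D^mw\approx R\,\Op(k)\ph,\qquad\Lambda\pi\approx\Op(\pi'k)\ph,\qquad\Pi\,p(D)\ph\approx0 .
\]
\end{lemma}

\begin{proof}
The function $h^\perp=\kappa\Lambda\pi$ is controlled, and $\Pi h^\perp=0$ on $B_3$. From \eqref{top} and (R1)--(R3) we get
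\begin{equation}\label{hperp}
\Pi^\perp D^mw\approx Rh^\perp,\qquad\Lambda\pi\approx\pi'h^\perp .
\end{equation}
The tensor $\Pi^\perp D^mw$ is symmetric in all its $m+l$ arguments, so $(\Id-\mathrm{Sym})Rh^\perp\approx0$. The kernel of the symbol $F\mapsto(\Id-\mathrm{Sym})(F\otimes\zeta^m)$ is the range of $p(\zeta)$. This symbol therefore has constant rank and a smooth pseudo-inverse. Applying the latter gives $h^\perp\approx p(D)h^\perp$.

Next, put $e=R^*(QD^mw)+\sum_{j\ge1}(D^jJ)^*M_j-\ph$. Then $\|e\|_2\le C\eps$. We test \eqref{EL} with $\eta X$ and commute $\eta$ with $\Lambda D^l$. This gives
\[
|\langle\eta e,\Lambda D^lX\rangle|\le C\eps\|X\|_{W^{m+l,q'}}\qquad\text{for }X\in C^\infty(\T,\R^d).
\]
Hence $\|p(D)(\eta e)\|_q\le C\eps$, and so $p(D)e\approx0$. By (R3), \eqref{normal} and \eqref{hperp}, this says
\[
\Op(p\hat Qp)h^\perp\approx p(D)\ph .
\]
Applying $\Pi$ gives the third assertion. Applying $\Op(k)$ gives $h^\perp\approx\Op(k)\ph$, and \eqref{hperp} yields the other two.
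\end{proof}

\subsection{The antisymmetric potential}

Let $G(z)=\bar k(z)$. It satisfies $G\Pi=0$ and is positive definite on $\Pi^\perp\W$. The next lemma is algebraic.

\begin{lemma}\label{alg}
For some $M$, there are injective linear maps $S(z):\W\to\R^M$, smooth in $z$ near $\mathcal K$, with the following properties.

(a) In Case A, $(\partial_{wC}S)F=S(FC^T)$ for every $n\times n$ matrix $C$.

(b) Define a quadratic map $\beta:\W\to\R^M$ by
\[
\psi\cdot\beta(F)=-\tfrac12F\cdot\overline{k(\partial_Y\hat Q)k}\,F-\psi\cdot(\partial_{GF}S)F,\qquad Y=S^T\psi .
\]
Then $\beta(F)=\Omega_0(F)SF+\beta_1(\Pi F)F$ for linear maps $\Omega_0:\W\to so(M)$ and $\beta_1:\W\to\mathrm{Hom}(\W,\R^M)$ that are smooth in $z$.
\end{lemma}

\begin{proof}
In Case B, take $S=G^{1/2}$. In Case A, invariance of the energy under linear changes of parameters gives
\[
a(y,wC,C^T\zeta)=\det C\;a(y,w,\zeta)\qquad(\det C>0).
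\]
The function $\zeta\mapsto F\zeta\cdot a^+F\zeta$ is homogeneous of degree $-n$. Composing such a function with $C^T$ divides its spherical mean by $\det C$, as one sees by integrating over $1<|\zeta|<\rho$ and letting $\rho\to\infty$. Consequently,
\[
F\cdot G(y,wC)F=(FC^T)\cdot G(y,w)(FC^T).
\]
The quadratic form on $d\times d$ matrices given by
\[
\Xi\mapsto F\cdot GF+|\Pi\Xi\Pi|^2+|\Xi\Pi^\perp|^2,\qquad F=\Xi(w^+)^T,
\]
is therefore unchanged when $w$ is replaced by $wC$. It is positive definite. Let $S_0$ be its positive square root, and put $SF=S_0(Fw^T)$. Then $S(y,wC)F=S(y,w)(FC^T)$, which implies (a). In both cases,
\begin{equation}\label{length}
|SF|^2=F\cdot GF+|\Pi Fw^T|^2,
\end{equation}
where the last term is absent in Case B.

Now let $\Pi F=0$. Differentiating $a^+=a^+aa^+$ shows that $\Pi^\perp(\partial_Ya^+)\Pi^\perp=-a^+(\partial_Ya)a^+$. Hence
\[
\psi\cdot\beta(F)=\tfrac12F\cdot(\partial_YG)F-\psi\cdot(\partial_{GF}S)F .
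\]
Choose $\psi=SF$. Then $Y=GF$ by \eqref{length}. The last term of \eqref{length} has zero derivative in $w$ where $\Pi F=0$, so
\begin{equation}\label{orth}
SF\cdot\beta(F)=\tfrac12\partial_Y\big(F\cdot GF-|SF|^2\big)=0 .
\end{equation}

Let $\Sigma$ be the orthogonal projection onto $S\Pi^\perp\W$. On this subspace define a symmetric bilinear map $b$ by $b(SF,SF)=\beta(F)$. For $v$ in the subspace, put $C_v=(\Id-\frac13\Sigma)\,b(v,\Sigma\,\cdot)$. Differentiating \eqref{orth} in $F$ gives $2v\cdot b(v,\Sigma\xi)=-\Sigma\xi\cdot b(v,v)$ for all $\xi$. Thus $C_v^Tv=-\frac13\Sigma b(v,v)$, and $(C_v-C_v^T)v=b(v,v)$.

For arbitrary $F$, set $\Omega_0(F)=C_v-C_v^T$ with $v=S\Pi^\perp F$. The quadratic map $\beta(F)-\Omega_0(F)SF$ vanishes whenever $\Pi F=0$. It therefore has the form $\beta_1(\Pi F)F$.
\end{proof}

From now on we fix $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and write $N=N_\eta(t)$.

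\begin{proposition}\label{system}
Let $v=\eta S\ph$. There are $\Omega\in L^2(\T,so(M))$ and a matrix function $Z$, both independent of $t$, such that $\|\Omega\|_2+\|Z\|_\cZ\le C\eps$ and
\[
\Big|\langle v,\Lambda\psi\rangle-\int\psi\cdot(\Omega+Z)v\Big|\le C(\eps N+t)\tn\psi\qquad\text{for all }\psi\in\cA^M .
\]
Moreover, $N\le C(|v|_{\infty,t}+\eps N+t)$.
\end{proposition}

\begin{proof}
The last assertion follows from the second relation of Lemma \ref{rep}, since $S$ has a smooth left inverse. For the first, write $\equiv$ for equality up to $C(\eps N+t)\tn\psi$, and put $Y=S^T\psi$. By \eqref{pair1},
\[
\langle v,\Lambda\psi\rangle\equiv\langle\eta\ph,\Lambda Y\rangle-\int\eta\,\psi\cdot(\Lambda S)\ph .
\]
The $L^2$ norms of $Y$ and $[\eta,\Lambda]Y$ are at most $Ct\tn\psi$, and $\Lambda\ph$ is $f$ minus its mean. Hence
\begin{equation}\label{start}
\langle v,\Lambda\psi\rangle\equiv\int\eta f\cdot Y-\int\eta\,\psi\cdot(\Lambda S)\ph .
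\end{equation}

\emph{The first integral.}
Let $V^\perp=\Pi^\perp D^mw$ and $V^\top=\Pi D^mw$. By \eqref{normal}, $\partial_YQ[V^\top,V^\top]=0$. Using (R3) for $M_0$, we obtain
\[
\int\eta f\cdot Y\equiv-\int\partial_YQ\big[\eta V^\perp,\tfrac12V^\perp+V^\top\big].
\]
Let $\sigma F=i^m(kF)\otimes\zeta^m$. Lemma \ref{rep} gives $\eta V^\perp=\Op(\sigma)(\eta\ph)+e$ with $|e|_{2,t}\le C(\eps N+t)$. We may drop $e$ by \eqref{pair2}. We then move $\Op(\sigma)$ to the other factor and commute its adjoint with the components of $Y$, using \eqref{pair1}.

In the second argument of $\partial_YQ$ we insert Lemma \ref{rep} and $V^\top=\Pi Rp(D)h$, and we compose symbols by (R1) and (R2). The errors have $L^{2,1}(B_1)$ norm at most $C\eps$, so \eqref{pair2} allows us to drop them. The result is
\[
\int\eta f\cdot Y\equiv-\int\eta\ph\cdot\Big(\tfrac12\Op\big(k(\partial_Y\hat Q)k\big)\ph+\Op\big(k(\partial_Y\hat Q)\Pi p\big)h\Big).
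\]
Here $Y(x)$, like $z(x)$, stands to the left of all multipliers.

The last term occurs only in Case A. From $a\Pi=0$ and $\Pi=ww^+$ we get
\[
a^+(\partial_Ya)\Pi=-\Pi^\perp\partial_Y\Pi=-\Pi^\perp Yw^+ .
\]
Thus $\Op(k(\partial_Y\hat Q)\Pi p)h=-\Pi^\perp Yw^+h$. We also have
\[
\int\eta\Pi\ph\cdot Yw^+h\equiv\int p(D)(\eta\Pi\ph)\cdot Yw^+h\equiv0 .
\]
The first step uses $h=p(D)h$ and \eqref{pair1}, since $p(\zeta)$ commutes with left multiplication by matrices. The second uses \eqref{pair2} and the third relation of Lemma \ref{rep}. Therefore
\begin{equation}\label{first}
\int\eta f\cdot Y\equiv\int\eta\ph\cdot\Big(-\tfrac12\Op\big(k(\partial_Y\hat Q)k\big)\ph+Yw^+h\Big).
\end{equation}

\emph{The second integral.}
Up to errors of size $C\eps$ in $L^{2,1}(B_1)$, the chain rule, (R2) and Lemma \ref{rep} give
\[
\Lambda S=R^*D^mS=\partial_hS,\qquad\Pi^\perp h=R^*V^\perp=\Op(k)\ph .
\]
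These errors can again be dropped. Since $\Pi h=w(w^+h)$, Lemma \ref{alg}(a) gives $\psi\cdot(\partial_{\Pi h}S)\ph=\ph\cdot Yw^+h$. In \eqref{start}, this cancels the last term of \eqref{first}. So the tangential part of $h$, which the equation does not control, has disappeared:
\[
\langle v,\Lambda\psi\rangle\equiv-\int\eta\Big(\tfrac12\ph\cdot\Op\big(k(\partial_Y\hat Q)k\big)\ph+\psi\cdot(\partial_{\Op(k)\ph}S)\ph\Big).
\]

\emph{Averaging.}
By (R4), the right-hand side equals
\[
\int\psi\cdot\big(\eta\beta(\ph)+Z_1\eta\ph\big)\qquad\text{with }\|Z_1\|_\cZ\le C\eps ,
\]
where $Z_1$ does not depend on $\psi$. Choose $\eta_1\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. In Case A we have $\bar p=\frac1n\Id$, and so
\[
\Pi\ph=n\Pi p(D)\ph-n\Pi(p(D)-\bar p)\ph .
\]
Lemma \ref{rep} and (R4) show that $\|\eta_1\Pi\ph\|_\cZ\le C\eps$. By Lemma \ref{alg}(b), the proposition holds with
\[
\Omega=\Omega_0(\ph),\qquad Z=\big(Z_1+\beta_1(\eta_1\Pi\ph)\big)S^+,
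\]
where $S^+$ is a smooth function of $z$ that is a left inverse of $S$ near $\mathcal K$.
\end{proof}

\section{A conservation law}

The following theorem is modelled on \cite[Theorem 4.1]{dLG}, with $\cZ$ in place of the Lorentz space. It does not refer to a variational problem.

\begin{theorem}\label{cons}
There are $\theta_0>0$ and $C$, depending only on $m$ and $M$, with the following property. Let $W=\Omega+Z$ be an $M\times M$ matrix function on $\T$, with $\Omega$ antisymmetric and
\[
\theta:=\|\Omega\|_2+\|Z\|_\cZ<\theta_0 .
\]

(i) There are matrix functions $A\in\cA$ and $B\in L^\infty$ such that
\begin{equation}\label{aux}
\Lambda A=AW+B,\qquad\|A\|_\infty+\|A^{-1}\|_\infty\le C,\qquad\|\Lambda A\|_2+\|B\|_\infty\le C\theta .
\end{equation}

(ii) For $v\in L^2(\T,\R^M)$, let $\cE(\psi)=\langle v,\Lambda\psi\rangle-\int\psi\cdot Wv$. Then the conservation law
\begin{equation}\label{law}
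\langle Av,\Lambda\psi\rangle+\langle v,\Gamma(A^T,\psi)\rangle=\cE(A^T\psi)-\int\psi\cdot Bv
\end{equation}
holds for all $\psi\in\cA^M$.

(iii) If $0<t\le1$ and $|\cE(\psi)|\le\delta\tn\psi$ for all $\psi\in\cA^M$, then
\[
|v|_{\infty,t}\le C(\delta+t\|v\|_2).
\]
\end{theorem}

The left-hand side of \eqref{law} depends only on the derivatives of $\psi$. On the right, the critical potential $W$ has been replaced by the bounded potential $B$.

\begin{proof}[Proof of Theorem \ref{cons} (ii)]
Insert $\Lambda(A^T\psi)=A^T\Lambda\psi+(\Lambda A)^T\psi+\Gamma(A^T,\psi)$ into the definition of $\cE(A^T\psi)$, and use \eqref{aux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cons} (iii)]
The norm $|\cdot|_{\infty,t}$ is continuous on $L^2$. By the Hahn--Banach theorem, there is $\chi\in L^2$ with
\[
\langle Av,\chi\rangle=|Av|_{\infty,t},\qquad\|\chi\|_{2,1}\le C,\qquad\|\chi\|_{q'}\le t .
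\]
Put $\psi=J\chi$. Then $\tn\psi\le C$ and $\|\psi\|_2\le Ct$, and $\chi-\Lambda\psi$ is a constant of size at most $Ct$. From \eqref{law} and \eqref{pair1} we obtain
\[
|v|_{\infty,t}\le C|Av|_{\infty,t}\le C\big(\theta|v|_{\infty,t}+\delta+t\|v\|_2\big).
\]
The first term on the right is absorbed if $\theta_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cons} (i)]
Take $P$ from Lemma \ref{gauge}, and let $Z_0=\Lambda P-P\Omega$. As in \cite{dLG}, we look for $A$ in the form $(\Id+\tilde A)P$. A direct calculation gives
\[
\Lambda A-AW=\big(\Lambda\tilde A-\Theta(\tilde A)\big)P,
\]
where
\[
\Theta(\tilde A)=\big((\Id+\tilde A)(PZ-Z_0)-\Gamma(\tilde A,P)\big)P^T .
\]
The space $\cZ$ is an $\cA$-module that contains $L^{2,1}$. By Lemmas \ref{comm} and \ref{gauge}, the affine map $\Theta:\cA\to\cZ$ therefore has Lipschitz constant at most $C\theta$, and $\|\Theta(0)\|_\cZ\le C\theta$. For small $\theta_0$, the map $J\Theta$ is a contraction on $\cA$. Its fixed point satisfies $\|\tilde A\|_\cA\le C\theta$, so $A$ is invertible with the stated bounds. Finally, $\Lambda\tilde A-\Theta(\tilde A)$ is minus the mean of $\Theta(\tilde A)$. Hence $B=\Lambda A-AW$ is bounded by $C\theta$.
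\end{proof}

\section{Regularity}

We can now prove the main results. The terminology is that of Section \ref{problems}.

\begin{theorem}\label{main}
Let $m\ge1$ and $d>n=2m$. Let $\Phi\in W^{m+1,2}\cap W^{1,\infty}(U,\R^d)$ be a weak immersion that is critical for an elliptic energy \eqref{energy}. Then every point of $U$ has a neighbourhood $U'$ and a bi-Lipschitz map $\Psi\in W^{m+1,2}(U',\R^n)$ such that $\Phi\circ\Psi^{-1}$ is a $C^\infty$ embedding. It is real analytic if the coefficients of $\cF$ are.
\end{theorem}

\begin{theorem}\label{nonpar}
Let $n=2m$ and $m+l\ge2$. Let $u\in W^{m+l,2}\cap W^{l,\infty}(U,\R^d)$ be critical for a Lagrangian of critical growth whose symbol $a(z,\zeta)$ is positive definite for $z\in\mathcal K$ and $\zeta\ne0$. Then $u\in C^\infty(U)$. It is real analytic if the coefficients of $L$ are.
\end{theorem}

\begin{proof}[Proof of both theorems]
\emph{Higher integrability.}
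Localize near a point as in Section \ref{local}. For small $r$, Theorem \ref{cons} applies to the system of Proposition \ref{system}. Together they give
\[
N\le C(\eps N+t)\qquad\text{for }0<t\le1 .
\]
The constant is independent of $r$ and $t$, and $N$ is finite. Fixing $r$ small enough, we conclude that $N\le Ct$. Hence $\eta\Lambda\pi\in L^q$, and \eqref{Dpi} shows that $\pi\in W^{m,q}(B_{1/2})$. Returning to the original variables, we have
\[
\pi\in W^{m,q}_{\rm loc}(U)\subset C^{0,1/4}_{\rm loc}(U).
\]

\emph{Smoothness in Case B.}
Now $z$ is continuous. Write the Euler--Lagrange equation as
\[
\int Q(z)D^mw\cdot D^{m+l}X=\sum_{j=-l}^m\int L_j\cdot D^{j+l}X .
\]
Here $L_j$ is a polynomial of weight at most $\min\{n,n-j\}$, and $L_m$ does not contain $D^mw$. We use the interior theory of linear systems with continuous coefficients that satisfy the Legendre--Hadamard condition \cite[Chapter 6]{Mo}. If the right-hand side lies in $W^{-m-l,s}_{\rm loc}$ with $2\le s<\infty$, then a $W^{m+l,2}$ solution lies in $W^{m+l,s}_{\rm loc}$. All spaces in the following argument are local.

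Suppose $D^mw\in L^{2/\vartheta}$ with $0<\vartheta<1$, as we know for $\vartheta=2/q$. Put $\delta=\frac12\min\{\vartheta,1-\vartheta\}$ and $n/s=m\vartheta-\delta$. The Gagliardo--Nirenberg inequality gives $D^iw\in L^{n/(i\vartheta)}$. For $0\le j<m$, it follows that
\[
L_j\in L^{n/((n-j)\vartheta)}\subset W^{j-m,s}.
\]
The terms with $j<0$ are at least as good as the term with $j=0$. For $1\le i<m$, Sobolev's inequality gives $D^iw\in L^{n/(i\vartheta-\delta)}$, so $L_m\in L^s$. Thus $D^mw\in L^s$, and we may replace $\vartheta$ by $\vartheta-\delta/m$. Under iteration $\vartheta$ tends to $0$, so $D^mw\in L^s$ for all finite $s$.

Now $Q(z)$ and $L_m$ are H\"older continuous, and the other $L_j$ are divergences of H\"older continuous fields. Schauder estimates give $D^mw\in C^{0,\alpha}$. In the same way, $D^mw\in C^{i,\alpha}$ implies $D^mw\in C^{i+1,\alpha}$. Smooth solutions of analytic elliptic systems are analytic \cite[Chapter 6]{Mo}. This proves Theorem \ref{nonpar}.

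\emph{Smoothness in Case A.}
The Gauss map is continuous. Choose coordinates in $\R^d$ such that $\pi(x_0)=e_1\wedge\ldots\wedge e_n$, and let $\Psi$ consist of the first $n$ components of $\Phi$. Near $x_0$, the matrix $D\Psi$ takes values in a compact subset $\mathcal K'$ of $GL^+(n)$. For $x,x'$ near $x_0$, let $B'$ be the ball about $x$ of radius $2|x-x'|$, and let $C_0$ be the mean of $D\Psi$ on $B'$. The inequalities of Poincar\'e and Morrey give
\[
\mathrm{dist}(C_0,\mathcal K')+\frac{|\Psi(x)-\Psi(x')-C_0(x-x')|}{|x-x'|}\le C\|D^2\Psi\|_{L^n(B')}.
\]
The right-hand side is small. So $\Psi$ is bi-Lipschitz on a small ball $U'$, and its image is open.

By the chain rule, $D^{j+1}(\Phi\circ\Psi^{-1})\circ\Psi$ is a polynomial of weight $j$ in the derivatives of $D\Phi$, with bounded coefficients. Hence $\Phi\circ\Psi^{-1}$ is the graph of a function $u\in W^{m+1,2}\cap W^{1,\infty}$.

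By mollification and dominated convergence, the first variation at $\Phi$ vanishes for all compactly supported fields in $W^{m+1,2}\cap W^{1,\infty}$. These include $X\circ\Psi$ for $X\in C_c^\infty(\Psi(U'),\R^d)$. Since $E$ is invariant under the change of parameters $\Psi$, the function $u$ is critical for the energy of its graph. This is a problem of Case B. It is elliptic because no nonzero vertical vector is tangent to a graph. Theorem \ref{nonpar} completes the proof.
\end{proof}

Theorem \ref{nonpar} with $l=0$ also covers maps into a closed submanifold $\mathcal N\subset\R^d$, for Lagrangians that are elliptic in the directions tangent to $\mathcal N$. Indeed, let $\mathrm{pr}$ be the nearest point projection. A constrained critical point is then a free critical point of the elliptic Lagrangian obtained by evaluating $L$ on $\mathrm{pr}\circ u$ and adding $|D^m(u-\mathrm{pr}\circ u)|^2$.

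Our results are interior ones, and the definition of a weak immersion excludes branch points. The proof also depends on the leading term being a quadratic form, because $G$ is built from the inverse of a linear symbol. It does not apply to anisotropic integrands that merely have quadratic growth.

\end{document}
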